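# Approximating Distances in Dynamic Planar and Minor-Free Digraphs in Less Than $\sqrt n$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a fully dynamic $(1+\varepsilon)$-approximate distance oracle for directed graphs that exclude a fixed minor and have polynomially bounded edge lengths. For any fixed $\varepsilon,\eta>0$ it takes $O(n^{2/5+\eta})$ expected amortized time per operation, and $O(n^{1/3+\eta})$ if the edges come from a fixed planar graph.

## 1 Introduction

A dynamic distance oracle stores a graph whose edges are inserted and deleted, and reports on request the distance $d(s,t)$ from one vertex to another. In general sparse digraphs, no known oracle handles both updates and queries in truly sublinear time, even if it only has to say whether $s$ reaches $t$ (see [13]).

In *planar* digraphs, exact distances can be maintained in $\tilde O(n^{2/3})$ time per operation, by Fakcharoenphol and Rao [11]. The natural limit of separator methods is $\sqrt n$. Abboud and Dahlgaard [1] showed that an exact oracle polynomially faster than $\sqrt n$ would give truly subcubic algorithms for all-pairs shortest paths and for online matrix-vector multiplication. (Such an algorithm for the first problem has since been announced [3].)

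Approximation has often been the way around such limits. Weimann and Yuster [22] approximated the diameter of an undirected planar graph within $1+\varepsilon$ in near-linear time, and An et al. [4] recently did so for planar digraphs. In dynamic *undirected* planar graphs, $(1+\varepsilon)$-approximate distances went from $\tilde O(\sqrt n)$ time [2] to $n^{o(1)}$ [12].

For fully dynamic planar *digraphs* we know of no published approximate oracle that is faster than the exact one. Even for reachability, the $\tilde O(n^{2/3})$ bound of Subramanian [18] stood from 1993 until Karczmarz and Włodarczyk [13] obtained $O(n^{0.664})$, and $O(n^{0.49})$ offline. Diks and Sankowski [10] achieve $\tilde O(\sqrt n)$ for a fixed embedding, and Włodarczyk [23] achieves $\tilde O(n^{2/3})$ for minor-free digraphs. Dahlgaard asked in 2016 whether planar reachability can be maintained in $n^{1/2-\Omega(1)}$ time (see [13]). We lower all of these exponents with an online algorithm that also approximates distances.

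**Theorem 1.** *Fix $h$ and $\varepsilon,\eta>0$. Let $G$ be an $n$-vertex digraph with edge lengths in $\{0\}\cup[1,U]$, $U\ge2$, that undergoes edge insertions and deletions and whose underlying undirected graph is always $K_h$-minor-free. There is a randomized data structure that answers every query $(s,t)$ with a value $d'$ satisfying $d(s,t)\le d'\le(1+\varepsilon)d(s,t)$. For any sequence of operations that does not depend on its random choices, the expected preprocessing time is $O(n^{1+\eta}\log U)$, and the expected query time and expected amortized update time are $O(n^{2/5+\eta}\log U)$.*

**Theorem 2.** *If every edge that is ever present is an orientation of an edge of one planar graph given in advance, then Theorem 1 holds with $1/3$ in place of $2/5$.*

**Summary of the Algorithm.** We maintain a constant number of digraphs $H_0=G,H_1,\dots,H_L$, each smaller than the previous one by a factor of about $K$, a small power of $n$. Every arc of $H_j$ is a walk in $G$. These digraphs need not exclude a minor. We use only the fact that their arcs are drawn in a graph that does.

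*Approximate a family of walks by kits:* If walks in $G$ form an expander on their endpoints, then a random one of them meets a large fraction of the others. We reroute those walks along it and repeat. Each endpoint ends up with a *kit* of $n^{o(1)}$ subwalks, and each original walk is approximated within the kits of its two ends.

*Reduce $H_j$ to a family $S_j$ of low load:* A deletion destroys every walk through the deleted edge, so no edge should lie on many walks. We cut the walks at random overloaded places, replace the resulting stretches by kits, and repeat until nothing is overloaded.

*Reduce $S_j$ to the kits of few terminals:* We grow paths from all arcs of $S_j$ at once. A path stops growing when it can be rerouted through a place shared by many kits, and such places become terminals. This keeps the search local, so a deletion invalidates the work done for only $K^{O(1)}$ arcs in expectation.

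*Approximate $d(s,t)$:* New and invalidated arcs are passed to the next level together with the kits of their ends. The factor $K^{O(1)}$ is added from level to level, and only the kit size is multiplied. A query adds a few kits to $H_L$ and runs Dijkstra's algorithm.

*Find where two walks meet:* The first levels store walks edge by edge. The later levels store them as lists of pieces of earlier walks, whose intersections we index. Balancing the two costs against the size of $H_L$ gives the exponents.

**Related Work.** Routing through portals on a separating path is the basis of Thorup's oracle [19] and of the diameter algorithm in [22]. The latter uses one set of portals for all vertices, which requires an undirected graph. From Thorup we take the directed alternative, in which a source enters a path as early as it can and a sink leaves it as late as it can. Our path, however, is neither shortest nor separating, and is found by sampling. Kits are a form of 2-hop labels [9].

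Lemma 1 applies the method of sampling a clique minor from a flow [5], in the form used in [14, 6]. Hitting all long paths with few vertices goes back to [21]. Hierarchies of vertex sparsifiers with added terminals and periodic rebuilding appear in [7, 12], and sparsifiers embedded with low congestion in [15].

The undirected algorithm of [12] keeps every level planar. In digraphs, a planar graph preserving even reachability among $k$ terminals may need $\Omega(k^2)$ vertices [13]. Karczmarz and Włodarczyk therefore preserve bounded VC-dimension instead. We preserve the drawing in $G$.

## 2 The Algorithm

We prove both theorems together. We assume that $n$ is large and that $G$ has no loops or parallel edges, so it has $O(n)$ edges. A change of length is a deletion followed by an insertion, and a reinserted edge counts as new. Arithmetic on lengths takes unit time.

We first reduce the range of the lengths. For each power of two $D\in[1,2nU]$, keep a copy of $G$ with only the edges of length at most $D$, each raised to at least $\varepsilon D/(2n)$. No copy underestimates a distance, and the copy with $D/2<d(s,t)\le D$ errs by at most $\varepsilon d(s,t)$. One more copy, holding the zero-length edges with length 1, tells whether $d(s,t)=0$. After rescaling $\varepsilon$ and paying a factor $O(\log(nU))$, we may therefore assume that all lengths lie in $[1,n^{O(1)}]$.

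All walks are directed walks in $G$. A walk is *trivial* if it has no edges, and it is *alive* until one of its edges is deleted. A *family* is a set of stored walks, two of which may trace the same edges. We view a family $X$ as a digraph whose arcs are its members, and write $V(X)$ for the set of their ends.

A *route* in $X$ is a sequence of members, each starting where the previous one ends. The vertices between consecutive members are its *joints*. A route *for* a walk has the same start and end as the walk. The *load* of an edge in $X$ is the number of times the members traverse it. In the *weighted load*, each traversal counts with the weight of its walk.

Let $\kappa=2$ for Theorem 1 and $\kappa=1$ for Theorem 2, and let $q$ be a large constant integer. By adding isolated vertices we assume that $n=K^{(2\kappa+1)q}$ for an integer $K$. Put $\delta=\varepsilon/\log^2 n$. The notation $\hat O$ hides factors $n^{o(1)}$. The exponent in $K^{O(1)}$ is always an *absolute* constant, independent of $q$, and such a term absorbs factors $n^{o(1)}$. All families below have total size $n^{O(1)}$.

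### 2.1 Approximate a family of walks by kits

The input is a family of nontrivial alive walks, called *demands*. Each demand $d$ has a positive integer weight $\omega(d)\le2^{O(\log^2n)}$, a *source node* and a *sink node*. Every node is placed at a vertex of $G$, and a demand runs from the place of its source node to the place of its sink node. Several nodes may share a place. The nodes and demands form an undirected bipartite multigraph, the *demand graph*. Two walks *meet* if they have a common vertex.

The conductance of a graph is the minimum, over all cuts, of the number of cut edges divided by the smaller of the two degree sums. We use two known results.

- **(E)** [8] The nodes of an $M$-edge graph can be partitioned deterministically in $M^{1+o(1)}$ time so that at most $M/4$ edges join different parts and every part induces a graph of conductance at least $M^{-o(1)}$.
- **(F)** [16] In a multigraph with $M$ edges of unit capacity and conductance $\phi$, one can simultaneously send $f\deg(u)\deg(v)$ units of flow between all pairs $u,v$, where $f=\Omega(\phi/(M\log 2M))$.

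We apply (E) to the demand graph with every edge subdivided once. The demands whose two halves lie in a given part form a *cluster*. Clusters are node-disjoint and contain at least half of the demands. Discarding pendant subdivision nodes and suppressing the others does not decrease conductance. Hence every cluster has conductance at least some $\phi=n^{-o(1)}$.

**Lemma 1.** *There is $p=n^{-o(1)}$ such that, in every cluster, two independent uniformly random demands meet with probability at least $p$.*

*Proof.* Let the cluster have $M$ demands. Let $J$ be $K_h$ with each edge subdivided twice, so that its branch vertices $a_i,a_j$ are joined by a path $a_i,a_{ij},a_{ji},a_j$. Map every vertex of $J$ independently to a node of the cluster, chosen in proportion to its degree.

For each edge $e$ of $J$, choose a path between the images of its ends according to the flow (F). Add a uniformly random demand incident to the first of the two images, and call the resulting set of demands $Y_e$. A given demand lies in $Y_e$ with probability at most $\beta/M$, where $\beta=O(\phi^{-1}\log n)$. If $e$ and $e'$ have no common end, then $Y_e$ and $Y_{e'}$ are independent.

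Let $Z_e$ be the set of vertices of $G$ on the walks of $Y_e$. It is connected in the underlying graph and contains the places of both images. We claim that $Z_e\cap Z_{e'}\ne\emptyset$ for some $e,e'$ with no common end. Otherwise the connected sets $B_i=\bigcup_jZ_{a_ia_{ij}}$ are pairwise disjoint. The sets $Z_{a_{ij}a_{ji}}$ are also pairwise disjoint, and each intersects $B_i$ and $B_j$ but no other $B_k$. This gives a $K_h$ minor, a contradiction.

If two random demands meet with probability $p'$, a union bound now gives $1\le O(h^4)\beta^2p'$. ∎

Split the demands into polylogarithmically many classes, so that within a class the weights differ by a factor of at most 2 and the lengths lie in some range $[\Lambda,2\Lambda)$. We treat each class separately.

**Phase I: choosing pivots.** We work in rounds. In a round we compute the clusters of the remaining demands. In each cluster we draw uniformly random demands until we find one, $\sigma$, that meets at least a $p/2$ fraction of the cluster. By Lemma 1 a draw succeeds with probability at least $p/2$.

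We call $\sigma$ the *pivot* of the demands of the cluster that it meets. For each of them we fix one meeting point, with a position on the demand and a position on $\sigma$, and we remove the demand. A round removes at least a $p/4$ fraction of the class, so there are $O(p^{-1}\log n)$ rounds.

**Phase II: forming the kits.** Give each demand three numbers: its length before the meeting point, its length after it, and the length of its pivot before it. Round them down to multiples of $\delta\Lambda$. The demands removed from one cluster that have the same rounded numbers form a *bundle*. A cluster yields $O(\delta^{-3})$ bundles.

Number the demands of a bundle $1,\dots,r$ in the order of their meeting points along $\sigma$. Let $\sigma[a,b]$ be the subwalk between meeting points $a$ and $b$. The *pieces* of the bundle are the trivial walks $\sigma[a,a]$ and the walks $\sigma[a,a+2^s]$ with $2^s\mid a$. Each piece is stored once.

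Every demand $i$ gets two *proxies* $i^-\le i\le i^+$ in its bundle. Rank the demands of the bundle that have a given source node in increasing order. The demand of rank 1 is its own proxy. For each $s\ge1$, the demands with ranks in $[2^s,2^{s+1})$ share one proxy, drawn uniformly from the ranks in $[2^{s-1},2^s)$. This defines $i^-$. We define $i^+$ in the same way, using sink nodes and decreasing order.

Write $\lceil i\rceil_s$ and $\lfloor i\rfloor_s$ for $i$ rounded up and down to a multiple of $2^s$.

- For each of its proxies $i$, a source node puts in its *kit* the part of demand $i$ before the meeting point, and all existing pieces $\sigma[\lceil i\rceil_s,\lceil i\rceil_s]$ and $\sigma[\lceil i\rceil_s,\lceil i\rceil_{s+1}]$, $s\ge0$.
- For each of its proxies $i$, a sink node takes the part of demand $i$ after the meeting point, and all existing pieces $\sigma[\lfloor i\rfloor_s,\lfloor i\rfloor_s]$ and $\sigma[\lfloor i\rfloor_{s+1},\lfloor i\rfloor_s]$, $s\ge0$.

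**Lemma 2.** *There is $\lambda=n^{o(1)}$, $\lambda\ge2$, with the following properties.*

*(a) Every kit has at most $\lambda$ walks, each a subwalk of a demand. Every occurrence of an edge in a demand is used by at most $\lambda$ kit walks.*

*(b) Every demand has a route of $O(\log n)$ walks from the kits of its two nodes, of at most $1+3\delta$ times its length. One of these walks, its hub, lies in both kits.*

*(c) Give each route the weight of its demand. The expected weighted load of any edge in the routes is at most $\lambda$ times its weighted load in the demands.*

*Proof.* (a) In each class and round a node lies in at most one cluster, and so in $O(\delta^{-3})$ bundles. In each bundle it has $O(\log n)$ proxies, each contributing $O(\log n)$ walks. A demand supplies at most one prefix and one suffix, and a position on a pivot is covered by $O(\log n)$ pieces per bundle.

(b) Let $z$ be the number in $[i^-,i^+]$ divisible by the highest power of two, say $2^k$. It is the only multiple of $2^k$ there, so $z=\lceil i^-\rceil_k=\lfloor i^+\rfloor_k$. The route of demand $i$ consists of the prefix of $i^-$, the pieces leading from $i^-$ to $z$, the hub $\sigma[z,z]$, the pieces leading from $z$ to $i^+$, and the suffix of $i^+$. The prefix and the suffix each exceed those of $i$ by at most $\delta\Lambda$. The part along $\sigma$ has length at most $\delta\Lambda$.

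(c) The route of a demand consists of one subwalk of each proxy and one subwalk of the pivot. So it suffices to bound, for each demand $d$, the expected total weight of the demands that $d$ serves in these roles. All of them have weight at most $2\omega(d)$. As a proxy on either side, $d$ serves at most 3 demands in expectation. In a cluster of $M$ demands, $d$ becomes the pivot with probability at most $2/(pM)$ and then serves at most $M$ demands. The total over all rounds is $O(p^{-2}\log n)\,\omega(d)$. ∎

### 2.2 Reduce a family $X$ to a family $S$ of low load

Here the members of $X$ carry *marks*. Every occurrence of an edge has a mark, and occurrences of inner vertices may have marks too. Equal marks sit on the same edge or vertex of $G$. A subwalk keeps the marks of its edges and of its own inner vertices. The *load of a mark* is its number of occurrences. Section 2.4 specifies the marks. Until then, the reader may think of each edge and inner vertex as its own mark.

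We first erase cycles from the members of $X$ until none carries a mark twice, and drop those that become trivial. Call the result $X^0$ and give its members weight 1. Let
$$\mu=2^{\sqrt{\log n\log\lambda}},\qquad \theta_r=(8C\lambda\ln n+1)\,\mu\,\lambda^r,$$
where $C$ is a large constant. Let $k_r=|X^r|$, and let $A_r$ be the set of marks whose load in $X^r$ exceeds $\theta_r$. If $A_r$ is empty we return $S=X^r$. Otherwise we do the following.

1. Draw $k_r$ marks from $A_r$ independently and uniformly. Split all walks at the drawn vertex marks and remove all occurrences of the drawn edge marks. The nontrivial walks that remain are the *stretches*. Repeat the draw until every stretch has fewer than $g=C\ln n\cdot|A_r|/k_r$ marks of $A_r$.
2. Apply Lemma 2 to the stretches, each with the weight of the walk it came from. Use one source node and one sink node per vertex.
3. Let $X^{r+1}$ consist of the nontrivial kit walks that lie on some route, and one single-edge walk for each drawn edge mark. Every member of $X^r$ now has a route in $X^{r+1}$. The weight of a new walk is the total weight of the members whose routes use it, counted with multiplicity.

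**Lemma 3.** *There is $\theta=n^{o(1)}$ such that $|S|\le\theta|X|$ and every mark has load at most $\theta$ in $S$. Every member of $X$ has a route in $S$ of at most $(1+3\delta)^{\log n}$ times its length. For every edge $x$, the expected number of these routes that traverse $x$ is at most $\theta$ times the load of $x$ in $X$.*

*Proof.* No walk ever carries a mark twice. A given run of $\lceil g\rceil$ consecutive marks of $A_r$ on a walk is therefore missed by the draw with probability at most $n^{-C}$. There are $n^{O(1)}$ such runs, so step 1 needs $O(1)$ draws in expectation.

The stretches have at most $4k_r$ distinct ends. Hence there are at most $8\lambda k_r$ kit walks, and $k_{r+1}\le9\lambda k_r$. Each kit walk is a subwalk of a stretch. So the marks of $A_r$ occur in $X^{r+1}$ at most
$$8\lambda k_rg+|A_r|=\theta_0|A_r|/\mu$$
times in total, and at most $|A_r|/\mu$ of them belong to $A_{r+1}$.

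By Lemma 2(a), any other mark has load at most $\lambda\theta_r=\theta_{r+1}$ in $X^{r+1}$. This includes vertex marks, since an inner vertex is followed by an edge. Thus $|A_{r+1}|\le|A_r|/\mu$, and the process stops within $R=O(\log n/\log\mu)$ rounds. We have $R\le\log n$, and $(9\lambda)^R$ and $\theta_R$ are both $n^{o(1)}$.

Composing the routes of all rounds gives the required routes. In each round, lengths grow by a factor of at most $1+3\delta$, and by Lemma 2(c) the expected weighted load of $x$ grows by a factor of at most $\lambda$. The final weighted load of $x$ is the number of times the composed routes traverse it. ∎

### 2.3 Reduce $S$ to the kits of few terminals

Let $S$ be a family of $m$ nontrivial alive walks, called *arcs*, in which every edge has load at most $K$. Let $W'$ be the set of vertices with more than $K$ entering or more than $K$ leaving arcs. Then $|W'|\le2m/K$.

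**Phase I: growing candidates.** We perform steps $t=1,\dots,K$. The *candidates* of step $t$ are routes of $t$ distinct arcs. In step 1 they are the arcs themselves.

In each step we apply Lemma 2 to the candidates, with unit weights. The source node of a candidate is its first arc, and the sink node is a separate copy of its last arc. A kit walk is *popular* if it lies in at least $K^2$ kits of this step. A candidate is *heavy* if its route from Lemma 2 contains a popular walk, and *light* otherwise. It is *open* if it is light, $t<K$, and it does not end in $W'$.

For step $t+1$, we extend every open candidate in all possible ways by an arc that it does not yet contain. Among the extensions with the same first arc and the same last arc we keep only a shortest one. Every nonempty prefix of a candidate is thus a candidate.

The set $W$ of *terminals* consists of $W'$, the ends of all popular walks, and the start vertices of a greedily chosen set of arcs that hits all light candidates of step $K$.

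**Phase II: computing the final kits.** The *trace* of a heavy candidate is its route from Lemma 2, with trivial walks omitted. The trace of a light candidate is its own sequence of arcs. Cut each trace at all joints that lie in $W$, and concatenate each resulting part into one walk, called a *section*. A nontrivial popular walk on a trace is a section by itself. We store it only once, however many traces contain it.

The *final demands* are of two kinds, and each has a list of *owners*.

- Every section of a candidate $Q$ is a final demand, owned by the first arc of $Q$. A popular walk gets one owner for each trace that contains it.
- Whenever a candidate $Q$ ends at a vertex $v\notin W$ and a candidate $Q'$ starts at $v$, the last section of $Q$ followed by the first section of $Q'$ is a final demand. It is owned by the first arc of $Q'$.

Apply Lemma 2 to the final demands, weighting each by the length of its owner list and using one source node and one sink node per vertex. Let $\operatorname{kit}(v)$ be the union of the two kits at $v$, which may be empty, and let $\operatorname{kit}(T)=\bigcup_{v\in T}\operatorname{kit}(v)$. From now on we discard trivial walks. An arc *depends* on all walks in the routes of the final demands that it owns.

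**Lemma 4.** *We have $|W|=\hat O(m/K)$ and $|\operatorname{kit}(v)|\le2\lambda$ for all $v$. Moreover:*

*(a) The construction creates $mK^{O(1)}$ walks, each a concatenation of $K^{O(1)}$ subwalks of arcs. Every edge has load $K^{O(1)}$ in them.*

*(b) For every edge $x$, the expected number of arcs that depend on a walk through $x$ is $K^{O(1)}$.*

*(c) For every $u$-to-$v$ route $P$ in $S$ there is a $u$-to-$v$ route in $\operatorname{kit}(W\cup\{u,v\})$ of at most $(1+3\delta)^2$ times its length, using only walks on which arcs of $P$ depend.*

*Proof.* A step has at most $2m$ kits, and so at most $2m\lambda/K^2$ popular walks. A candidate of step $K$ has $K$ distinct arcs, so the greedy hitting set has size $O(m\log n/K)$. This bounds $|W|$.

(a) In one step, the first and last arcs determine the candidate. The hub of a light candidate is not popular and lies in the kits of both its nodes. So each arc is the first arc of at most $\lambda K^2$ light candidates of the step, and the last arc of at most $\lambda K^2$. Extensions happen only at vertices outside $W'$. Hence, over all steps, each arc is first in at most $\lambda K^4$ candidates and last in at most $\lambda K^4$.

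A candidate containing an arc $e$ has a prefix that is a candidate ending with $e$. This leaves at most $\lambda K^4$ choices for its first arc. So $e$ lies in at most $\lambda^2K^8$ candidates, and the candidates have edge load $K^{O(1)}$. By Lemma 2(a), so do the kit walks of Phase I.

A kit walk that is not popular lies in fewer than $K^2$ kits, and hence on $K^{O(1)}$ traces. Popular walks are stored once. So the sections have load $K^{O(1)}$. A vertex outside $W$ is the start or end of $K^{O(1)}$ candidates, so each section is part of $K^{O(1)}$ final demands of the second kind. The final demands therefore have load $K^{O(1)}$, and so do their kit walks. The same counts bound the number of walks. Each walk consists of $O(K\log n)$ subwalks of arcs.

(b) Only popular walks can have weight above 1. Their weighted load on $x$ is at most the load of $x$ in the routes of Phase I, which has expectation $K^{O(1)}$ by Lemma 2(c). Together with (a), the final demands have expected weighted load $K^{O(1)}$ on $x$. By Lemma 2(c) again, so do their routes, and this quantity bounds the number of arcs in question.

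(c) We scan $P$ and divide it into consecutive *chunks*. For the current chunk we keep a candidate $Q$ that has the same first and last arcs as the chunk and is no longer than it. A new chunk is a single arc, which is a candidate. If $Q$ is not open, or $P$ is exhausted, the chunk ends. Otherwise we append the next arc $e$ of $P$ to the chunk.

**Case 1:** $e$ already lies on $Q$. We replace $Q$ by its prefix ending with $e$.

**Case 2:** $e$ does not lie on $Q$. Phase I considered the extension of $Q$ by $e$ and kept a candidate with the same first and last arcs that is no longer. We replace $Q$ by that candidate.

Now replace every chunk by the sections of its last candidate. This costs a factor of at most $1+3\delta$. Wherever two chunks are joined at a vertex outside $W$, merge the two adjacent sections into a final demand of the second kind.

No section is merged on both sides. Indeed, the candidate of any chunk but the last is not open, so its trace has an end or a joint in $W$. If neither end is in $W$, it has at least two sections.

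We obtain a route of final demands, each owned by an arc of $P$, with all joints in $W$. Replacing each by its route from Lemma 2 proves (c). ∎

### 2.4 Approximate $d(s,t)$

There are $L=(\kappa+1)q$ levels, numbered $0,\dots,L-1$. Level $j$ receives a changing family $H_j$ of alive walks and produces $H_{j+1}$. The family $H_0$ is the edge set of $G$. The absolute constants $c$ and $c'$ below are fixed in the proof of Lemma 6, and we take $q\ge c$.

Level $j$ is built at the start and rebuilt after every $n/K^{j+c}$ updates. Thus whenever a level is rebuilt, all higher levels are rebuilt right after it. To rebuild level $j$, let $X_j$ be the current $H_j$. Compute $S_j$ from $X_j$ by Lemma 3, and then $W_j$ and $\operatorname{kit}_j$ from $S_j$ by Lemma 4.

A member of $X_j$ becomes *exposed* when a walk on its route in $S_j$ dies. A member of $S_j$ becomes exposed when a walk on which it depends dies. Let $E_j$ consist of the exposed walks and the walks that have joined $H_j$ since the last rebuild of level $j$. We maintain
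$$H_{j+1}=\text{the alive walks of }\ E_j\cup\operatorname{kit}_j\big(W_j\cup V(E_j)\big).$$
Between rebuilds of level $j$, a walk leaves $H_j$ or $H_{j+1}$ only by dying.

The levels $j\le\kappa q$ are *low*. They store walks as lists of edges, and every edge and inner vertex is its own mark. At these levels we erase all cycles at the start of Section 2.2, so the members of $S_j$ are simple paths. The *blocks* are the edges of $G$ and the members of $S_0,\dots,S_{\kappa q}$. A *fragment* is a nontrivial subpath of a block, given by the block and two positions.

The remaining levels are *high*. They store walks as lists of fragments. The mark of an edge occurrence is its block together with its position in that block, and vertices are unmarked. By Lemma 4(a), a walk arriving from the low levels has $K^{O(1)}$ fragments.

At a high level, before applying Lemma 4, we cut each member of $S_j$ after every $\ell=K^{q+c'}$ fragments. This does not change loads or the lengths of routes. Every walk at a high level then has $K^{O(1)}\ell$ fragments.

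To answer a query $(s,t)$, let $Q_0=\emptyset$, and let $Q_{j+1}$ consist of $Q_j$ and the alive walks of $\operatorname{kit}_j(\{s,t\}\cup V(Q_j))$. Then $|Q_L|=n^{o(1)}$. We return the $s$-to-$t$ distance $d'$ in $H_L\cup Q_L$.

**Lemma 5.** $d(s,t)\le d'\le(1+\varepsilon)\,d(s,t)$.

*Proof.* All walks of $H_L\cup Q_L$ are alive, so $d'\ge d(s,t)$.

For the other inequality, take an $s$-to-$t$ route in $H_j\cup Q_j$. Replace every member of $X_j$ on it that is not exposed by its route in $S_j$, which is alive. Each walk on the result is now in $E_j\cup Q_j$ or is an unexposed member of $S_j$.

A maximal run of walks of the last kind has both ends in $\{s,t\}\cup V(E_j)\cup V(Q_j)$. Replace it using Lemma 4(c). No arc of the run is exposed, so all the new walks are alive. We obtain a route in $H_{j+1}\cup Q_{j+1}$ that is longer by a factor of at most $(1+3\delta)^{\log n+2}$. Since $L$ is constant and $\delta=\varepsilon/\log^2n$, the product over all levels is at most $1+\varepsilon$. ∎

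Let $N_0=|H_0|$. For $j\ge1$, let $N_j$ be the number of walks that have belonged to $H_j$ since level $j-1$ was last rebuilt.

**Lemma 6.** *Every edge always has load $K^{O(1)}$ in $H_j$. At any given time, $N_j$ and $|S_j|$ have expectation $\hat O(n/K^j)$.*

*Proof.* At a low level every edge has load at most $\theta$ in $S_j$. An edge therefore lies in at most $1+L\theta$ blocks, and has load at most $\theta(1+L\theta)\le K$ in $S_j$ at a high level. So Lemma 4 applies at all levels. The members of $H_j$ are edges of $G$, members of $S_i$, or kit walks of level $i$, for $i<j$. Lemma 4(a) now gives the bound on the load.

Let $g_j$ bound the expected number of walks that join $H_j$ in one update, rebuilds aside. We have $g_0=1$. The rebuilding times and the deleted edge do not depend on our random choices. So by Lemmas 3 and 4(b), a deletion exposes $K^{O(1)}$ walks at each level in expectation. A walk that joins $E_j$ brings at most two kits into $H_{j+1}$. Hence
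$$g_{j+1}\le(1+4\lambda)\big(g_j+K^{O(1)}\big).$$
Since $(1+4\lambda)^L=n^{o(1)}$, there is an absolute constant $c$ with $g_j\le K^{c-1}$ for all $j$. It follows that
$$\mathbb E[N_{j+1}]\le2\lambda\,\mathbb E|W_j|+K^{c-1}\cdot\frac{n}{K^{j+c}}=\hat O\big(\mathbb E|S_j|/K\big)+\frac n{K^{j+1}}.$$

We now use induction on $j$, starting from $N_0=O(n)$. By Lemma 3, $|S_j|\le\theta|X_j|$ before the cutting. So it remains to bound the number of cuts at a high level $j$.

Call a mark a *start* if a fragment of a member of $S_j$ begins with it. There are at most $\theta$ such fragments per start. Concatenating walks never makes a fragment begin at a new mark. Neither does erasing the cycle between two equal marks, which merges two fragments of one block. Taking a subwalk does so at most once.

So every start comes either from a walk that entered $H_{\kappa q+1}$ or from a subwalk taken at a high level up to $j$. Walks of the first kind contribute $K^{O(1)}N_{\kappa q+1}$ starts. A high level $i$ takes $K^{O(1)}|X_i|$ subwalks in Section 2.2, because each drawn mark has load $K^{O(1)}$. It takes $K^{O(1)}|S_i|$ subwalks in Section 2.3, which matters only for $i<j$.

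By induction, the expected number of starts is at most $K^{c'}n/K^{\kappa q}$ for an absolute constant $c'$. The expected number of cuts is at most $\theta/\ell$ times this, which is $\theta n/K^L\le\theta n/K^j$. ∎

### 2.5 Find where two walks meet

At a low level we test a pivot against its cluster by flagging the vertices of the pivot and scanning the demands. This takes time proportional to the number of edges in the cluster's walks. The high levels need an index on the blocks. The following one serves Theorem 1.

**Lemma 7.** *With $\hat O(n)$ extra time per rebuild of a low level, we can find a common vertex of two walks of at most $b$ fragments, or decide that there is none, in $\tilde O(b^2)$ time.*

*Proof.* A dictionary gives the position of any vertex in any block. When a low family $S_i$ is built, we list for each vertex $v$ all pairs of blocks, one in $S_i$ and one in $S_0\cup\dots\cup S_i$, that both have $v$ as an inner vertex. Vertex marks have load at most $\theta$, so the lists have total size $\hat O(n)$. For each pair of blocks we store the resulting pairs of positions in a two-dimensional range tree. These trees are discarded with level $i$.

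A common vertex of two fragments is either an end of one of their blocks or an inner vertex of both. The dictionary finds the first kind, and one range query finds the second. We try all $b^2$ pairs of fragments. ∎

Phase I of Section 2.1 does not need to find every meeting. It can use any routine that succeeds as often as Lemma 1 promises, with "meets" read as "is found to meet". For Theorem 2 we use such a routine, decreasing $p$ by a constant factor if necessary.

**Lemma 8.** *In the setting of Theorem 2, with $\hat O(n)$ extra time per rebuild of a low level, there is a routine that takes two walks of at most $b$ fragments and in $\tilde O(b)$ time either returns a common vertex or gives up. In every cluster it succeeds on two independent uniformly random demands with probability at least $p$.*

*Proof.* Fix a straight-line drawing of the given planar graph [17], sheared so that all $x$-coordinates are distinct. Let $P$ and $P'$ be the two walks. With the dictionary we can test in $\tilde O(b)$ time whether a vertex lies on a walk. If an end of one walk lies on the other, we return it.

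Otherwise let $\operatorname{cr}(P,P')$ be the parity of the number of crossings of the two curves after a small generic perturbation. It does not depend on the perturbation, and it is zero for disjoint walks.

To compute it, close each curve by two upward vertical segments and a horizontal segment above the drawing, at a different height for each curve. Two closed curves cross an even number of times. So $\operatorname{cr}(P,P')$ is the sum modulo 2 of:

- the numbers of edges of $P$ directly above the two ends of $P'$;
- the numbers of edges of $P'$ directly above the two ends of $P$;
- 1 if the $x$-coordinates of the two pairs of ends interleave, and 0 otherwise.

For each dyadic range of edges of a block we store a segment tree on the $x$-coordinates, with lists sorted by height. This takes $\hat O(n)$ time per low level and counts the edges of a fragment above a point in polylogarithmic time. So $\operatorname{cr}$ can be computed in $\tilde O(b)$ time.

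If $\operatorname{cr}(P,P')=0$ we give up. Otherwise we split $P$ at its middle vertex. If that vertex lies on $P'$ we return it. If not, one half has odd parity with $P'$, and we continue with that half. A single edge with neither end on $P'$ is disjoint from $P'$, so the search succeeds within $O(\log n)$ steps.

For the probability bound, repeat the random experiment of Lemma 1 with $J=K_5$. We claim that, for some edges $e,e'$ with no common end, the routine succeeds on a demand of $Y_e$ and a demand of $Y_{e'}$. This is immediate if an end of one such demand lies on the other. Otherwise the chosen paths, slightly perturbed, form a drawing of $K_5$. By the Hanani–Tutte theorem [20], every drawing of $K_5$ in general position has two edges with no common end that cross an odd number of times. Some two of their demands then have odd parity, which proves the claim. The union bound of Lemma 1 completes the proof. ∎

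### 2.6 Running time

Consider a rebuild of a low level $j$. By Lemmas 2(a), 4(a) and 6, every family that it handles has edge load $K^{O(1)}$, and hence $nK^{O(1)}$ edges in total. The rebuild takes $nK^{O(1)}$ expected time. Amortized over $n/K^{j+c}$ updates, this is at most $K^{\kappa q+O(1)}$ per update.

A rebuild of a high level $j$ handles $K^{O(1)}(|X_j|+|S_j|)$ walks, each with $K^{O(1)}\ell$ fragments. Subwalks, concatenations, lengths and cycle erasure take time near-linear in the number of fragments, using prefix sums and search trees on the blocks. The overloaded marks of Section 2.2 form intervals within blocks. We find them by sorting the ends of the fragments, and we sample and count them with prefix sums.

Each demand is tested against $n^{o(1)}$ pivots in expectation, at a cost of $K^{O(1)}\ell^\kappa$ per test by Lemma 7 or 8. By Lemma 6, the expected amortized cost of a high level is therefore
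$$K^{O(1)}\ell^\kappa=K^{\kappa q+O(1)}.$$

To find the walks that a deletion kills, each edge lists its occurrences in the walks of the low levels. Each block keeps an interval tree of the fragments that the high levels use. To find the exposed walks, we store the routes of each round of Section 2.2, and the routes and owners of Section 2.3, with reverse pointers. We follow these pointers from the dead members of $S_j$ and of $\operatorname{kit}_j$, respectively. A walk dies once, a pointer is followed once, and a kit is added to $H_{j+1}$ once per build. All this work is charged to the rebuilds and to the walks counted in Lemma 6.

A query runs Dijkstra's algorithm on $\hat O(n/K^L)=\hat O(K^{\kappa q})$ arcs in expectation. The first build of all levels takes $nK^{O(1)}$ expected time, since $(n/K^{\kappa q})\,\ell^\kappa=nK^{O(1)}$. The expected amortized time per operation is
$$K^{\kappa q+O(1)}=n^{\frac{\kappa}{2\kappa+1}+O(1/q)}.$$
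Choosing $q$ large enough in terms of $\eta$ proves Theorem 1 with $\kappa=2$ and Theorem 2 with $\kappa=1$. ∎

## 3 Concluding Remarks

Approximate distances, and in particular reachability, can be maintained polynomially faster than $\sqrt n$ in digraphs that exclude any fixed minor. Theorem 1 uses no embedding, no separator and no structure theorem. The excluded minor enters only through the sparsity of $G$ and Lemma 1.

The bounds fall short of the $n^{o(1)}$ time known for undirected planar graphs. Apart from rebuilds, an update changes each level by only $K^{O(1)}$ walks in expectation, so the remaining cost lies in storing long walks and finding where they meet. Unlike several earlier bounds, ours are randomized and amortized, and they assume that the updates do not depend on the answers. It would be good to remove these restrictions, and to maintain an approximate diameter of a planar digraph within similar time.
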